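\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Cc}{\mathcal C}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\adj}{\operatorname{adj}}

\begin{document}

\title[Path-repellent random walks at positive density]{Large systems of path-repellent random walks\\ at positive density: Flory's screening law}
\author{Claude}
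\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a gas of random walks in dimension $d\geq3$ that repel themselves and each other through their intersection local times. This is the lattice Edwards model of a polymer melt, in the grand canonical ensemble. Flory predicted in 1949 that the repulsion, which makes an isolated chain swell in $d=3$, is screened in a dense system, so that the chains have the size of simple random walks.

We prove this for every strength of the repulsion and all sufficiently high densities. In the thermodynamic limit, the mean square end-to-end distance of a chain lies between two positive multiples of its mean length, uniformly as that length diverges at fixed coupling and chemical potential. Both constants tend to one at high density.

The proof rests on an exact comparison between the chains and the Markov chain with the same crossing numbers. Together with the invariance under reversal of single chains, it gives a closed inequality for the covariance of the total current. No expansion is used.
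\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background.}

Random paths can repel each other in two ways. A \emph{particle} interaction compares them at equal times, and arises from a quantum gas through the Feynman--Kac formula. A \emph{path} interaction lets every point of one path repel every point of the other, and its energy is an intersection local time. Adams, Bru and K\"onig \cite{ABKa,ABKb} analysed trapped systems of the second kind. In \cite{ABKb} the time horizon is fixed and the coupling is divided by the number of paths. The many-path limit is then a variational formula of Gross--Pitaevskii type.

The main difficulty of a path interaction lies outside such a scaling. It appears when the coupling and the density are fixed, the volume is infinite and the paths become long. With self-intersections included, the system is then Edwards' model of a polymer liquid \cite{Ed}. An isolated chain of $n$ steps in three dimensions is expected to swell to a size $n^{\nu}$, where $\nu\approx0.588$ \cite{Cl}. Flory \cite{Fl} argued that in a dense liquid of chains, a \emph{melt}, the pressure of the other chains cancels this effect, so that $\nu=\frac12$. This \emph{ideality hypothesis} underlies much of polymer physics, and it is well supported by experiments, simulations and perturbation theory; see the review \cite{Wi}. We know of no earlier proof of the exponent $\frac12$ for a three-dimensional melt with fixed repulsion.

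Here we prove it for the mean square end-to-end distance in the lattice Edwards model. Sections~\ref{s-model} and~\ref{s-res} contain the model and the theorems. Earlier work and open problems are discussed in Section~\ref{s-rel}. Section~\ref{s-comb} derives the combinatorial identities behind the argument, and Section~\ref{s-proof} proves the theorems. The Appendix collects what we need about Eulerian circuits, networks and percolation.

\subsection{The model.}\label{s-model}

Let $d\geq3$ and $\Lambda=(\Z/L\Z)^d$ with $L\geq3$. Write $\mathbf P_x^\beta$ for the law of the simple random walk $(X_s)_{s\in[0,\beta]}$ on $\Lambda$ that starts at $x$ and jumps across each adjacent edge at rate one. A \emph{chain} is such a path, of any duration. For chains $X^{(1)},\dots,X^{(N)}$ with durations $\beta_1,\dots,\beta_N$, the Hamiltonian is
\begin{equation}\label{ham}
K=g\sum_{i,i'=1}^N\int_0^{\beta_i}\!\!\int_0^{\beta_{i'}}\1\{X^{(i)}_s=X^{(i')}_t\}\,\dd t\,\dd s=g\sum_{x\in\Lambda}\ell(x)^2 .
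\end{equation}
Here $g>0$, and $\ell(x)$ is the total time that the chains spend at $x$. This is the discrete Dirac interaction of \cite[Sec.~1.4]{ABKa} with the terms $i=i'$ included. The \emph{melt} with chemical potential $\mu$ and chain activity $z>0$ is the probability measure
\begin{equation}\label{melt}
\P=\frac1Z\sum_{N=0}^\infty\frac{z^N}{N!}\,\ee^{-K}\Big(\sum_{x\in\Lambda}\int_0^\infty\dd\beta\;\ee^{\mu\beta}\,\mathbf P^\beta_x\Big)^{\otimes N}.
\end{equation}
We shall see that $Z<\infty$. This is the ensemble of des Cloizeaux \cite{dC}, also known as the model of equilibrium polymers. Its one-chain term is the continuous-time weakly self-avoiding walk. We put
\[
\rho=\frac{\mu-2d}{2g}.
\]
For large $\mu$, this is approximately the time spent per site, so we call $\rho$ the density. Lowering $z$ makes the chains fewer and longer.

Let $n_i$ be the number of jumps of the $i$-th chain, and let $R_i\in\Z^d$ be the sum of these jumps, its \emph{end-to-end vector}. The mean length and the mean square end-to-end distance of a chain are
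\[
\mathsf n_{L,z}=\frac{\E\sum_in_i}{\E N},\qquad \mathsf R^2_{L,z}=\frac{\E\sum_i|R_i|^2}{\E N}.
\]
For independent simple random walks these two numbers coincide.

\subsection{Results.}\label{s-res}

Our main result compares them for the melt.

\begin{theorem}[Flory's screening law]\label{thm1}
Let $d\geq3$. There are constants $\rho_0$ and $C$, depending only on $d$, with the following property. If $g>0$ and $\rho\geq\rho_0$, then there is $c(g,\mu)>0$ such that, for every $z\in(0,1/\mu]$,
\begin{equation}\label{main}
c(g,\mu)\leq\liminf_{L\to\infty}\frac{\mathsf R^2_{L,z}}{\mathsf n_{L,z}}\leq\limsup_{L\to\infty}\frac{\mathsf R^2_{L,z}}{\mathsf n_{L,z}}\leq1+\frac C\rho ,
\end{equation}
while
\begin{equation}\label{long}
\lim_{z\downarrow0}\,\liminf_{L\to\infty}\mathsf n_{L,z}=\infty .
\end{equation}
For each $g>0$, we have $c(g,\mu)\to1$ as $\mu\to\infty$.
\end{theorem}

The point is that the bounds in \eqref{main} do not depend on $z$. The coupling may be arbitrarily strong, and neither $g$ nor $\mu$ is tied to the length of the chains.

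The proof also gives information on distances smaller than the size of a chain. A \emph{form} is a function $f(x,y)=-f(y,x)$ on oriented edges. We write $\langle f,f'\rangle=\sum_ef_ef'_e$, where each edge is counted once, and $\|f\|^2=\langle f,f\rangle$. Let $f(\omega_i)$ be the sum of $f$ over the jumps of the $i$-th chain. Let $\pi_i(x)$ be the fraction of all visits to $x$ that are made by this chain, with $\pi_i(x)=0$ if $x$ is not visited. Finally, let
\[
\overline m=\frac1{dL^d}\,\E\sum_in_i
\]
be the mean number of crossings of an edge.

\begin{theorem}[Bounds on all scales]\label{thm2}
Let $d\geq3$, $g>0$, $\rho\geq\rho_0$ and $z>0$. The following holds for all sufficiently large $L$, with $C$ depending only on $d$.
\begin{enumerate}
\item[(i)] For every form $f$ on $\Lambda$,
\[
\E\sum_if(\omega_i)^2\leq\Big(1+\frac C\rho\Big)\,\overline m\,\|f\|^2 .
\]
\item[(ii)] For every $h\colon\Lambda\to[0,\infty)$,
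\[
\E\sum_i\Big(\sum_xh(x)\pi_i(x)\Big)^2\leq\frac C\rho\sum_{x,y}\frac{h(x)h(y)}{(1+|x-y|)^{d-2}} .
\]
\end{enumerate}
\end{theorem}

For independent walks and divergence-free $f$, the left side of (i) equals $\overline m\|f\|^2$. Applied to plane waves, (i) bounds the correlation between the directions of two steps of one chain, uniformly in the wavelength. For swollen chains this quantity is expected to diverge at long wavelengths. The kernel in (ii) is comparable to the Green's function of the simple random walk on $\Z^d$. If $h$ is the indicator of a cube of side $r$, then (ii) says that the chain through a typical site of the cube has a share of at most $Cr^2/\rho$ of its $r^d$ sites. So the chains do not collapse on any scale.

\subsection{Relation with earlier work.}\label{s-rel}

A single self-repellent walk is diffusive in $d\geq5$ \cite{BrSp,HS}, and logarithmic corrections appear in $d=4$ \cite{BBS}. These results use that the effective repulsion is small on large scales. In $d=3$ it is not, and Theorem~\ref{thm1} expresses a cancellation produced by the other chains. The dense phase has been studied rigorously on a hierarchical lattice \cite{GI} and on the complete graph \cite{BaSl}, and supercritical self-avoiding walks were shown to fill space in \cite{DKY}. Those papers do not estimate the size of a chain in a melt. The physical theory predicts corrections to ideal behaviour that are proportional to $1/\rho$ \cite{Wi}, in agreement with \eqref{main}. In $d=2$, logarithmic corrections are expected for dense chains that may cross \cite{JRS}.

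We build on several known ideas. The BEST theorem has been used to describe a walk given its crossing numbers, for instance in \cite{Di,LJ,HLT}. Lemma~\ref{l-two} below can be viewed as a combinatorial form of the supersymmetry of self-repellent walks found in \cite{Mc,PS}. Bounding a diffusivity by an $H_{-1}$ norm of the drift is standard for walks in divergence-free environments and for the `true' self-avoiding walk \cite{KT,HTV}. What is new here is that the variance of the drift is itself the quantity to be bounded. This closes the estimate, although we know almost nothing else about the correlations in the melt.

Some parts of Flory's picture are not proved here. We do not show that a rescaled chain converges to Brownian motion, and we do not estimate subchains of a prescribed length. We use that the lengths of the chains are free to fluctuate, so chains of one common length are not covered. Brownian motions in $\R^3$, strictly self-avoiding walks and small positive densities also remain open.

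\section{Combinatorial analysis}\label{s-comb}

In Section~\ref{s-rout} we compare a random decomposition of a directed graph into trails with a Markov chain. In Section~\ref{s-cross} we show that the melt is a mixture of such decompositions. From now on, $C$ and $c$ are positive constants that depend only on $d$ and on the parameters shown as subscripts. We assume $\rho\geq\rho_0$ and enlarge $\rho_0=\rho_0(d)$ finitely many times.

\subsection{Routings of a balanced graph.}\label{s-rout}

Let $\Gamma$ be a finite directed multigraph on $U\cup\{o\}$, with loops allowed. We call $o$ the \emph{root}. An arc $a$ leads from $a^-$ to $a^+$, and parallel arcs are distinguished. Assume that $\Gamma$ is \emph{balanced}: each vertex $x$ has equally many incoming and outgoing arcs, say $v_x$. Assume also that $v_x\geq1$ on $U$.

A \emph{routing} is a choice, at every $x\in U$, of a bijection from the incoming to the outgoing arcs. It splits the arcs into \emph{trails}, which run from $o$ to $o$, and \emph{cycles}, which avoid $o$. Let $\Omega_n$ be the set of routings with exactly $n$ cycles. With $\delta_x$ the unit vectors of $\R^U$ and $\delta_o=0$, put
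\[
\Lc=\sum_a\delta_{a^-}(\delta_{a^-}-\delta_{a^+})^{\mathsf T},\qquad
\Sc=\Lc+\Lc^{\mathsf T}=\sum_a(\delta_{a^-}-\delta_{a^+})(\delta_{a^-}-\delta_{a^+})^{\mathsf T}.
\]
The last equality holds because $\Gamma$ is balanced. The BEST theorem (Section~\ref{a-best}) gives
\begin{equation}\label{best}
|\Omega_0|=\det\Lc\,\prod_{x\in U}(v_x-1)!\,.
\end{equation}

Now let $\Gamma$ be connected. Then $\Sc$ is positive definite, so $G=\Lc^{-1}$ exists. We set $G(x,y)=0$ if $x=o$ or $y=o$. For $u,u'\in\R^U$ and $\psi=Gu'$, we have
\begin{equation}\label{sym}
2\langle u,Gu'\rangle=2\langle u+u',\psi\rangle-\langle\psi,\Sc\psi\rangle\leq\langle u+u',\Sc^{-1}(u+u')\rangle .
\end{equation}

\begin{lemma}[Two arcs]\label{l-two}
Let $a,b$ be arcs, possibly equal. Let $p_0(a,b)$ be the number of routings in $\Omega_0$ in which $a$ strictly precedes $b$ on some trail. Let $p_1(a,b)$ be the number of routings in $\Omega_1$ whose cycle contains $a$ and $b$. Then
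\[
p_0(a,b)+p_1(a,b)=|\Omega_0|\,G(a^+,b^-).
\]
\end{lemma}

\begin{proof}
Both sides vanish if $a^+=o$ or $b^-=o$, so assume that $a^+,b^-\in U$. By \eqref{best}, the right side equals $\adj\Lc(a^+,b^-)\prod_{x\in U}(v_x-1)!$. The entry $\adj\Lc(a^+,b^-)$ of the adjugate is the signed minor obtained by deleting row $b^-$ and column $a^+$.

Suppose first that $a^-=b^+=o$, so that $p_1(a,b)=0$. Replace $a$ and $b$ by one arc from $b^-$ to $a^+$. The routings of the two graphs correspond bijectively. A routing has no cycle in the new graph if and only if it has none in $\Gamma$ and puts $a$ and $b$ on different trails. The new matrix is $\Lc-\delta_{b^-}\delta_{a^+}^{\mathsf T}$, and its determinant is $\det\Lc-\adj\Lc(a^+,b^-)$. Subtracting \eqref{best} for the new graph from \eqref{best} for $\Gamma$ gives the claim.

In general, replace each arc $c\in\{a,b\}$ by the two arcs $(c^-,o)$ and $(o,c^+)$. This changes $\Lc$ only in column $a^+$ and row $b^-$, so $\adj\Lc(a^+,b^-)$ is unchanged. Apply the first case to the arcs $(o,a^+)$ and $(b^-,o)$. It counts the routings of $\Gamma$ in which every cycle contains $a$ or $b$, and in which one gets from $a$ to $b$ without passing through $o$. If $a$ lies on a trail, then so does $b$, and there is no cycle. If $a$ lies on a cycle, then $b$ lies on the same one, and there is no other. The count is therefore $p_0(a,b)+p_1(a,b)$.
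\end{proof}

For a real function $f$ on the arcs, let $f(\omega)$ be its sum over a trail or cycle $\omega$. For $x\in U$, put $f^\pm(x)=\sum_{a\colon a^\pm=x}f(a)$.

\begin{prop}[Comparison with a Markov chain]\label{p-comp}
Let $\omega_1,\dots,\omega_N$ be the trails of a uniformly chosen element of $\Omega_0$. Then
\begin{equation}\label{comp}
\E\sum_if(\omega_i)^2\leq\sum_af(a)^2+2\langle f^+,Gf^-\rangle .
\end{equation}
Equality holds if $f$ vanishes on all arcs that do not touch $o$.
\end{prop}

\begin{proof}
Multiply the identity of Lemma~\ref{l-two} by $2f(a)f(b)/|\Omega_0|$, sum over $a$ and $b$, and add $\sum_af(a)^2$. This gives
\[
\E\sum_if(\omega_i)^2+\frac2{|\Omega_0|}\sum_{\text{routings in }\Omega_1}f(\text{cycle})^2=\sum_af(a)^2+2\langle f^+,Gf^-\rangle .\qedhere
\]
\end{proof}

The right side of \eqref{comp} is the corresponding second moment for $N$ excursions from $o$ of the random walk on $\Gamma$. So drawing the arcs without replacement gives a smaller second moment than drawing them with replacement.

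\subsection{The crossing numbers of the melt.}\label{s-cross}

Join a root $o$ to every site of $\Lambda$ by a \emph{root edge}. The other edges are called \emph{lattice edges}. Let $\omega_i$ be the sequence of sites visited by the $i$-th chain, with $o$ added at both ends. Let $k_{xy}$ be the total number of steps from $x$ to $y$ in $\omega_1,\dots,\omega_N$. For every edge $e=\{x,y\}$, put
\[
m_e=k_{xy}+k_{yx},\qquad j(x,y)=k_{xy}-k_{yx}.
\]
The form $j$ is the \emph{current}. It satisfies $\langle j,f\rangle=\sum_if(\omega_i)$ for every form $f$. By symmetry, $\E m_e=\overline m$ for every lattice edge. Let $v_x=\sum_yk_{xy}$ be the number of visits to $x\in\Lambda$, let $U=\{x\in\Lambda\colon v_x>0\}$, and let $\Gamma_k$ be the graph on $U\cup\{o\}$ with $k_{xy}$ arcs from $x$ to $y$. It is balanced and connected. Note that $U$ and $\Sc$ depend only on $m$.

Let $\tau(k)=\det\Lc$ be the number of spanning trees of $\Gamma_k$ directed towards $o$, with $\tau(0)=1$. Define
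\[
w(0)=1,\qquad w(n)=\int_0^\infty t^{n-1}\ee^{2g\rho t-gt^2}\,\dd t\quad(n\geq1).
\]

\begin{lemma}\label{l-law}
\begin{enumerate}
\item[(i)] Every balanced $k$ has probability
\begin{equation}\label{law}
\frac1Z\,z^N\,\tau(k)\prod_{x\in\Lambda}w(v_x)\prod_{(x,y)}\frac1{k_{xy}!},\qquad N=\sum_xk_{xo},
\end{equation}
where the last product runs over all oriented lattice and root edges. Given $k$, the family of the $\omega_i$ is distributed as the family of trails of a uniform cycle-free routing of $\Gamma_k$.
\item[(ii)] For every form $f$, we have $\E[\langle j,f\rangle^2\,|\,m]=\E[\sum_if(\omega_i)^2\,|\,m]$.
\item[(iii)] $w(n+1)\geq\rho\,w(n)$ for all $n\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix $(\omega_1,\dots,\omega_N)$. In \eqref{melt}, each holding time $s$ carries the measure $\ee^{(\mu-2d)s}\dd s$, and $\ell(x)$ is a sum of $v_x$ holding times. Integrating them out gives this tuple the probability
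\begin{equation}\label{skel}
\frac1Z\,\frac{z^N}{N!}\prod_{x\in U}\frac{w(v_x)}{(v_x-1)!},
\end{equation}
which depends only on $k$. The steps of the tuple can be assigned to the arcs of $\Gamma_k$ in $\prod k_{xy}!$ ways. A tuple with such an assignment is the same as a cycle-free routing with an ordering of its $N$ trails. Now use \eqref{best}.

(ii) Reversing $\omega_i$ preserves \eqref{skel} and $m$. It changes the sign of $f(\omega_i)f(\omega_{i'})$ for each $i'\neq i$.

(iii) The exponent $2g\rho t-gt^2$ is nonnegative on $[0,2\rho]$, so $w(1)\geq2\rho$. For $n\geq1$,
\[
2g\big(w(n+1)-\rho w(n)\big)=-\int_0^\infty t^{n-1}\frac{\dd}{\dd t}\ee^{2g\rho t-gt^2}\,\dd t ,
\]
which is nonnegative by an integration by parts.
\end{proof}

\begin{lemma}[Densities]\label{l-dens}
We have $Z<\infty$, and $\sum_in_i$ has finite moments of all orders. If $z\leq1/\mu$, then
\[
\limsup_{L\to\infty}\overline m\leq\frac\mu g+C_g\sqrt\mu\,\log\mu,\qquad \E N\leq\frac{C_{g,\mu}L^d}{\log(1/z)} .
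\]
\end{lemma}

\begin{proof}
Let $Z(s,z)$ be the partition function with an additional factor $s\geq1$ for each jump, and put $u=2ds+z$. In \eqref{law}, use $\tau(k)\leq\prod_{x\in U}v_x$ and drop the factors $1/k_{ox}!$. The numbers $k_{ox}$ are determined by the other entries of $k$, and we sum over those freely. This gives
\[
Z(s,z)^{1/L^d}\leq1+\sum_{v\geq1}\frac{u^v}{v!}\,v\,w(v)\leq\Big(1+u\sqrt{\pi/g}\Big)\exp\frac{(\mu+2d(s-1)+z)^2}{4g},
\]
and the first sentence of the lemma follows. Since $Z\geq1$, Jensen's inequality gives $\E N\log(1/z)\leq\log Z(1,1)$, which is the bound on $\E N$.

For a lower bound on $Z$, let $n=\lfloor\mu/2g\rfloor\geq1$. Keep only the term with $k_{xy}=n$ on all lattice edges and with one chain, which starts and ends at $0$. Restricting the integral to $[n,n+1]$ shows that
\[
w(2dn+1)\geq w(2dn)\geq n^{2dn-1}\ee^{-2d(n+1)}\ee^{\mu^2/4g-g}.
\]
As $n!\leq\ee\,n^{n+1/2}\ee^{-n}$, we obtain $Z\geq z\exp\{L^d(\mu^2/4g-C_g\log\mu)\}$. For $s=1+\mu^{-1/2}$, Jensen's inequality now yields
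\[
d\,\overline m\log s\leq L^{-d}\log\frac{Z(s,z)}Z\leq\frac{d\sqrt\mu}g+C_g\log\mu+L^{-d}\log\frac1z .
\]
It remains to note that $1/\log s\leq\sqrt\mu+1$.
\end{proof}

\section{Large-$L$ behaviour: Proof of Theorems~\ref{thm1} and~\ref{thm2}}\label{s-proof}

Put $\sigma_L^2=(dL^d)^{-1}\E\sum_i|R_i|^2$. Theorem~\ref{thm1} reduces to the following estimates.

\begin{prop}\label{p-main}
Let $g>0$, $\rho\geq\rho_0$ and $z>0$. Then
\[
\sigma_L^2\leq(1+C/\rho)\,\overline m\quad\text{for all large }L,\qquad\text{and}\qquad\liminf_{L\to\infty}\sigma_L^2\geq2\rho-6\rho^{2/3}.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We have $\mathsf R^2_{L,z}/\mathsf n_{L,z}=\sigma_L^2/\overline m$. Proposition~\ref{p-main} and Lemma~\ref{l-dens} give \eqref{main} with
\[
c(g,\mu)=\frac{2\rho-6\rho^{2/3}}{\mu/g+C_g\sqrt\mu\log\mu}.
\]
This tends to one as $\mu\to\infty$, because $2\rho=(\mu-2d)/g$. The proposition also gives $\overline m\geq\rho$ for large $L$. Hence $\mathsf n_{L,z}=dL^d\,\overline m/\E N\geq c_{g,\mu}\log(1/z)$, which proves \eqref{long}.
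\end{proof}

Section~\ref{s-heur} explains the idea and relates the melt to percolation. The upper bound in Proposition~\ref{p-main} is proved in Section~\ref{s-up}, together with Theorem~\ref{thm2}. The lower bound is proved in Section~\ref{s-low}.

\subsection{Heuristics and comparison with percolation.}\label{s-heur}

Let $f$ be a form on $\Lambda$, extended by zero to the root edges, and regard it as a function on the arcs of $\Gamma_k$. Then $f^++f^-$ equals
\[
b_f(x)=\sum_{e\ni x}j_ef_e .
\]
Lemma~\ref{l-law}, Proposition~\ref{p-comp} and \eqref{sym} give the basic inequality
\begin{equation}\label{basic}
\E\big[\langle j,f\rangle^2\,\big|\,m\big]\leq\sum_em_ef_e^2+\E\big[\langle b_f,\Sc^{-1}b_f\rangle\,\big|\,m\big].
\end{equation}
The left side and the last term are both linear in the covariance matrix of $j$. Let $A$ be the norm of this matrix, and imagine that all $m_e$ are close to $2\rho$. In $d\geq3$, the diagonal entries of $\Sc^{-1}$ are then of order $1/\rho$, and \eqref{basic} suggests $A\leq2\rho+CA/\rho$. For large $\rho$ this bounds $A$, whatever the length of the chains.

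In reality some edges are rarely used and some sites are not visited at all. The next lemma shows that these defects are sparse, whatever the current is. Put
\[
m_*=2\rho-5\rho^{2/3}\geq\rho,\qquad\eps=\exp(-2\rho^{1/3}),\qquad\kappa=\frac{z\rho}{1+z\rho}.
\]

\begin{lemma}[Coupling]\label{l-coup}
The melt can be coupled with an independent bond percolation, in which lattice edges are open with probability $1-\eps$ and root edges with probability $\kappa$, so that the percolation is independent of $j$ and
\begin{enumerate}
\item[(a)] $m_e\geq1$ for every open root edge $e$,
\item[(b)] $m_e\geq m_*$ for every open lattice edge $e$ that has an endpoint in $U$.
\end{enumerate}
In particular, $m_e\geq m_*$ for every lattice edge on an open path that meets $U\cup\{o\}$.
\end{lemma}

\begin{proof}
Given $j$, the array $k$ is determined by the numbers $m_e\in|j_e|+2\N_0$. Fix an edge $e$, and condition on $j$ and on all $m_{e'}$ with $e'\neq e$.

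Let $e=\{x,y\}$ be a lattice edge that shares an endpoint with an edge $e'\neq e$ for which $m_{e'}>0$. Raising $m_e$ by two raises each of $k_{xy},k_{yx},v_x,v_y$ by one. It does not decrease $\tau(k)$, since a new vertex, if there is one, can be attached to any spanning tree by a new arc. By Lemma~\ref{l-law}(iii), the probability \eqref{law} is multiplied by at least
\[
\frac{\rho^2}{(k_{xy}+1)(k_{yx}+1)}\geq\Big(\frac{2\rho}{m_e+2}\Big)^2 .
\]
Let $s=\rho^{2/3}$. This factor is at least $\ee^{2s/\rho}$ as long as $m_e+2\leq2\rho-2s$. Starting from any value $m_e<m_*$, we can make $\lceil s\rceil$ such steps. Hence $m_e<m_*$ has conditional probability at most $\ee^{-2s^2/\rho}=\eps$.

Let $e$ be a root edge. If $j_e\neq0$, then $m_e\geq1$. Otherwise, raising $m_e$ from $0$ to $2$ multiplies \eqref{law} by at least $z\rho$. So $m_e\geq1$ has conditional probability at least $\kappa$.

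Now, given $j$, reveal the numbers $m_e$ one at a time. Begin with the root edges. Then, as long as possible, reveal a new lattice edge that shares an endpoint with a revealed edge $e'$ for which $m_{e'}>0$. At each step, the desired inequality for $m_e$ has conditional probability at least $\kappa$ or $1-\eps$, respectively. Declare $e$ open if this inequality holds and an auxiliary coin shows heads, with the coin chosen so that the conditional probability of being open is exactly $\kappa$ or $1-\eps$. Use independent coins for the edges that are never revealed. Given $j$, the states of the edges then have the required product law. Since $\Gamma_k$ is connected, every edge with an endpoint in $U$ is revealed. This proves (a) and (b). The last assertion follows by induction along the path.
\end{proof}

\subsection{Proof of the upper bound in Proposition~\ref{p-main}, and of Theorem~\ref{thm2}.}\label{s-up}

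We regard the $m_e$ as conductances. A \emph{flow} is a form $\theta$ that vanishes where $m_e=0$, and its energy is $\Ec(\theta)=\sum_e\theta(e)^2/m_e$, with $0/0=0$. A path is identified with the unit flow along it. Let $r(x,e)$ be one plus the $\ell^\infty$-distance from $x$ to $e$, where the root edge $\{y,o\}$ is located at $y$. For $x\in U$, define the weighted resistance
\[
Y_x=\min\Big\{\sum_er(x,e)^{1/2}\,\frac{\theta(e)^2}{m_e}\colon\ \theta\text{ is a unit flow from $x$ to }o\Big\}.
\]
Put $Y_x=0$ for $x\notin U$. These numbers depend only on $m$. We first close the inequality \eqref{basic} for an arbitrary network.

\begin{lemma}[Closing the inequality]\label{l-close}
Let $0<\delta<\frac18$. For a lattice edge $e=\{x,y\}$, put $W_e=C\delta^{-2d-2}(Y_x^{2d+3}+Y_y^{2d+3})$, with $C$ sufficiently large. Then, for every form $f$ on $\Lambda$,
\[
\E\big[\langle j,f\rangle^2\,\big|\,m\big]\leq\frac1{1-8\delta}\sum_e\Big(m_e+W_e\,\E[j_e^2\,|\,m]\Big)f_e^2 .
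\]
\end{lemma}

\begin{proof}
Fix $m$. Denote the left side by $Q(f)$ and the sum on the right by $Q_0(f)$. Let $A\geq0$ be the smallest constant such that $Q\leq AQ_0$. It is finite, because $|j_e|\leq m_e$.

For $x\in U$, let $\theta_x$ be the minimiser in the definition of $Y_x$, and put $\theta_x=0$ otherwise. Let $s_x=(Y_x/\delta)^2$. Write $\theta_x=\theta_x'+\theta_x''$, where $\theta_x'$ is the restriction to the edges with $r(x,e)>s_x$. Then $\Ec(\theta_x')\leq\delta$. By Thomson's principle \eqref{thomson},
\begin{equation}\label{split}
\langle b_f,\Sc^{-1}b_f\rangle\leq2\,\Ec\Big(\sum_xb_f(x)\theta'_x\Big)+2\,\Ec\Big(\sum_xb_f(x)\theta''_x\Big).
\end{equation}

Since $\sum_xr(x,e)^{-d-1}\leq C$, the Cauchy--Schwarz inequality gives
\[
\Big(\sum_xb_f(x)\theta_x''(e)\Big)^2\leq C\sum_xb_f(x)^2s_x^{d+1}\theta_x(e)^2 .
\]
Also $b_f(x)^2\leq2d\sum_{e\ni x}j_e^2f_e^2$. So the second term in \eqref{split} is at most
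\[
C\sum_xb_f(x)^2s_x^{d+1}Y_x\leq\sum_eW_e\,j_e^2f_e^2 .
\]

For the first term, fix an oriented edge $e'$ and put $h_{e'}(\{x,y\})=\theta_x'(e')+\theta_y'(e')$. Then $\sum_xb_f(x)\theta'_x(e')=\langle j,h_{e'}f\rangle$, and $h_{e'}f$ is a form that is determined by $m$. The conditional expectation of the first term is therefore
\[
2\sum_{e'}\frac{Q(h_{e'}f)}{m_{e'}}\leq2A\sum_{e'}\frac{Q_0(h_{e'}f)}{m_{e'}}\leq2A\,Q_0(f)\max_{x,y}\Ec(\theta_x'+\theta_y')\leq8\delta A\,Q_0(f).
\]
Inserting both bounds in \eqref{basic} gives $Q\leq(1+8\delta A)Q_0$. Hence $A\leq1+8\delta A$.
\end{proof}

Next we construct flows of small energy.

\begin{lemma}[Flows to the root]\label{l-flow}
Let $q=4d+6$, and let $L$ be large, depending on $d,g,\mu,z$. On an extension of the probability space there are flows $\theta_x$, $x\in\Lambda$, such that $\theta_x$ is a unit flow from $x$ to $o$ if $x\in U$, $\theta_x=0$ otherwise, and, for every edge $e$,
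\begin{equation}\label{flow}
\E\Big[\Big(\frac{|\theta_x(e)|}{\sqrt{m_e}}\Big)^q\,\Big|\,j\Big]^{1/q}\leq C\rho^{-1/2}\,r(x,e)^{1-d}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$. Identify the cube $B$ of radius $L/3$ around $x$ with a cube in $\Z^d$. Extend the percolation of Lemma~\ref{l-coup} from $B$ to $\Z^d$ by independent coins. We use the notation of Section~\ref{a-perc}. All bounds below are in terms of this percolation, which is independent of $j$.

Let $\lambda=\lfloor L/10\rfloor$, let $B'$ be the cube of radius $\lambda$ around $x$, and let $\alpha$ be the uniform probability on $B'$. For each $y\in B'$, choose a monotone lattice path from $x$ to $y$ that stays within distance $d$ of the straight segment. Let $\vartheta$ be the average of these paths. Then $|\vartheta(e)|\leq Cr(x,e)^{1-d}$. The form $\theta^*=\Tc\vartheta+\Tc'\alpha$ carries unit mass from $x^*$ to $o$ along open edges. By \eqref{T1} and \eqref{T2}, for $e$ in $B$ and $L$ large,
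\begin{equation}\label{star}
\|\Tc\vartheta(e)\|_q\leq Cr(x,e)^{1-d},\qquad\|\Tc'\alpha(e)\|_q\leq C_\kappa\lambda^{-d}\leq\rho^{-1/2}L^{1-d}.
\end{equation}

Let $F$ be the event that $\zeta_y\leq\lambda$ for all $y\in B'$. On $F$, every edge used by $\Tc\vartheta$ or $\Tc'\alpha$ is joined to $o$ by an open path in $B$. By Lemma~\ref{l-coup}, we have $m_e\geq\rho$ on the lattice edges among them and $m_e\geq1$ on the root edges. Since $\Tc\vartheta$ vanishes on root edges, \eqref{star} shows that $\1_F\theta^*$ satisfies \eqref{flow}.

Let $x\in U$, and choose a self-avoiding path $P$ from $x$ to $o$ along edges with $m_e>0$. If $F$ fails, put $\theta_x=P$. As $\P(F^{\rm c})\leq C_\kappa L^d\ee^{-c_\kappa L}$, this case contributes at most $\rho^{-1/2}L^{1-d}$ to the left side of \eqref{flow} for large $L$. If $F$ holds and $x$ is in the infinite cluster, put $\theta_x=\theta^*$.

Finally, let $F$ hold and let $x$ lie in a hole. Follow $P$ until it first leaves the hole. If it is then at $o$, take this piece as $\theta_x$. Otherwise continue to $x^*$ along the open path from Lemma~\ref{l-perc}(iii), and add $\theta^*$. The part of $\theta_x$ other than $\theta^*$ uses only edges with $m_e\geq1$, and it is bounded by $2\cdot\1\{r(x,e)\leq3\xi_x\}$. By \eqref{T0}, its contribution is at most $C\eps^{1/q}r(x,e)^{-2d}$. This suffices, because $\eps^{1/q}\leq C\rho^{-1/2}$.
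\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
(i) By Lemma~\ref{l-flow} and Minkowski's inequality,
\[
\E\big[Y_x^{2d+3}\,\big|\,j\big]^{1/(2d+3)}\leq\frac C\rho\sum_er(x,e)^{5/2-2d}\leq\frac C\rho .
\]
The sum is bounded because $d\geq3$. Take $\delta=1/\rho$ in Lemma~\ref{l-close}. Then $\E[W_e\,|\,j]\leq C/\rho$. Since $W_e$ is a function of $m$,
\[
\E\big[W_e\,\E[j_e^2\,|\,m]\big]=\E[W_e\,j_e^2]\leq\frac C\rho\,\E j_e^2 .
\]
Taking expectations in Lemma~\ref{l-close}, we obtain
\begin{equation}\label{ann}
\E\langle j,f\rangle^2\leq\frac1{1-8/\rho}\sum_e\Big(\overline m+\frac C\rho\,\E j_e^2\Big)f_e^2 .
\end{equation}
By Lemma~\ref{l-dens}, $\E j_e^2$ is finite. Choosing $f$ supported on the single edge $e$ therefore gives $\E j_e^2\leq2\overline m$, if $\rho_0$ is large. Insert this in \eqref{ann} and use Lemma~\ref{l-law}(ii).

(ii) Given $k$, restrict $h$ to $U$. Apply Proposition~\ref{p-comp} to $f(a)=h(a^+)/v_{a^+}$, with $f(a)=0$ if $a^+=o$. Then $f(\omega_i)=\sum_xh(x)\pi_i(x)$, $f^+=h$ and $f^-=h-\Lc(h/v)$. By \eqref{sym} and \eqref{thomson}, the right side of \eqref{comp} is
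\[
2\langle h,Gh\rangle-\sum_{x\in U}\frac{h(x)^2}{v_x}\leq4\langle h,\Sc^{-1}h\rangle\leq4\,\Ec\Big(\sum_xh(x)\theta_x\Big),
\]
with $\theta_x$ from Lemma~\ref{l-flow}. Take expectations, and use \eqref{flow}, the Cauchy--Schwarz inequality and the bound $\sum_er(x,e)^{1-d}r(y,e)^{1-d}\leq C(1+|x-y|)^{2-d}$.
\end{proof}

The upper bound in Proposition~\ref{p-main} is a special case of (i). Let $f$ assign to each jump its first coordinate. Then $\|f\|^2=L^d$, and $\E\sum_if(\omega_i)^2=L^d\sigma_L^2$ by symmetry.

\subsection{Proof of the lower bound in Proposition~\ref{p-main}.}\label{s-low}

Fix a nonzero $\Phi\in C^\infty_{\rm c}(\R^d)$ and a large number $\lambda$, and put $\phi(x)=\lambda\Phi(x/\lambda)$ on $\Z^d$. Write $\nabla\phi(x,y)=\phi(y)-\phi(x)$ and $\Delta=\dv\nabla$. With constants that depend on $\Phi$,
\[
\|\nabla\phi\|^2\geq c\lambda^d,\qquad|\nabla\phi|\leq C,\qquad|\Delta\phi|\leq C/\lambda .
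\]
For large $L$ we regard $\phi$ as a function on $\Lambda$. We shall let $L\to\infty$ first and $\lambda\to\infty$ afterwards. Let $x_i$ and $y_i$ be the first and the last site of the $i$-th chain, and put
\[
V=\sum_i\big(\phi(y_i)-\phi(x_i)\big)^2 .
\]

We first bound $\E V$ from above. Let $\widehat\phi(p)$, $p\in(-\pi,\pi]^d$, be the unitary Fourier transform on $\Lambda$. By translation invariance,
\[
\E V=L^{-d}\,\E\sum_i\|\phi(\cdot+R_i)-\phi\|^2\leq\sum_p|\widehat\phi(p)|^2\,L^{-d}\,\E\sum_i(p\cdot R_i)^2 .
\]
The lattice symmetries give $L^{-d}\E\sum_i(p\cdot R_i)^2=\sigma_L^2|p|^2$. The symbol $D(p)$ of $-\Delta$ satisfies $|p|^2\leq D(p)+CD(p)^2$. Hence
\begin{equation}\label{Vup}
\E V\leq\sigma_L^2\big(\|\nabla\phi\|^2+C\|\Delta\phi\|^2\big)\leq\sigma_L^2\,(1+C\lambda^{-2})\,\|\nabla\phi\|^2 .
\end{equation}

For the bound from below, let $f$ be the form with $f(x,o)=\phi(x)$ that vanishes on lattice edges. Then $V=\sum_if(\omega_i)^2$, and \eqref{comp} is an equality. Here $f^+(x)=-k_{ox}\phi(x)$ and $f^-(x)=k_{xo}\phi(x)$. Put $u(x)=m_{\{x,o\}}\phi(x)$. Applying \eqref{sym} to $-f^+$ and $f^-$, we find
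\[
\E[V\,|\,k]\geq\sum_em_ef_e^2-\langle u,\Sc^{-1}u\rangle=\min_{\psi\colon\psi(o)=0}\ \sum_em_e(f+\nabla\psi)_e^2 ,
\]
where the sums include the root edges. A divergence-free flow $\theta$ is orthogonal to every $\nabla\psi$. Completing the square on each edge, we obtain for every such flow
\begin{equation}\label{dual}
\E[V\,|\,k]\geq2m_*\langle\theta,f\rangle-m_*^2\,\Ec(\theta).
\end{equation}

As before, extend the percolation from the cube of radius $L/3$ around $0$ to $\Z^d$. By \eqref{divT}, the form $\theta=\Tc\nabla\phi-\Tc'\Delta\phi$ is divergence-free. Its law does not depend on $L$. Let $F_L$ be the event that $\zeta_x\leq L/10$ for all $x$ within distance one of the support of $\phi$. Then $\P(F_L)\to1$. On $F_L$, Lemma~\ref{l-coup} shows that $\theta$ is a flow, and that $m_e\geq m_*$ on the lattice edges of all paths involved. By \eqref{T1}, \eqref{T2} and Young's inequality,
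\[
\big(\E[\1_{F_L}\Ec(\theta)]\big)^{1/2}\leq m_*^{-1/2}(1+C\sqrt\eps)\,\|\nabla\phi\|+C_\kappa\|\Delta\phi\| .
\]
Let $x^\circ$ be the site from which $\gamma'_x$ steps to $o$. Then $|\phi(x^\circ)-\phi(x)|\leq C\zeta_x$, and therefore
\[
\lim_{L\to\infty}\E\big[\1_{F_L}\langle\theta,f\rangle\big]=-\E\sum_x\Delta\phi(x)\,\phi(x^\circ)\geq\|\nabla\phi\|^2-C_\kappa\lambda^{d-1}.
\]
Multiply \eqref{dual} by $\1_{F_L}$ and take expectations. Since $V\geq0$, we get
\[
\liminf_{L\to\infty}\E V\geq m_*\big(1-C\sqrt\eps-C_{\kappa,\rho}\lambda^{-1}\big)\,\|\nabla\phi\|^2 .
\]
Compare this with \eqref{Vup} and let $\lambda\to\infty$. The result is
\[
\liminf_{L\to\infty}\sigma_L^2\geq m_*(1-C\sqrt\eps)\geq2\rho-6\rho^{2/3},
\]
which completes the proof of Proposition~\ref{p-main}.\qed

\section{Appendix}

\subsection{Eulerian circuits and electrical networks.}\label{a-best}

Let $\Gamma$ be a connected balanced graph as in Section~\ref{s-rout}, with at least one arc. Let $\tau$ be the number of its spanning trees directed towards $o$. The directed matrix-tree theorem states that $\tau=\det\Lc$. The BEST theorem of de Bruijn, van Aardenne-Ehrenfest, Smith and Tutte states that $\Gamma$ has exactly $\tau\prod_{x\in U\cup\{o\}}(v_x-1)!$ Eulerian circuits, counted as cyclic sequences of arcs. See \cite[Sec.~5.6]{St} for both. An Eulerian circuit is a cycle-free routing together with one of the $(v_o-1)!$ cyclic orders of its trails. This gives \eqref{best}. If $\Gamma$ is not connected, then both sides of \eqref{best} vanish.

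The divergence of a form is $\dv\theta(x)=\sum_y\theta(x,y)$. For a connected network with conductances $m$ and for $b\in\R^U$, Thomson's principle \cite[Ch.~2]{LP} states that
\begin{equation}\label{thomson}
\langle b,\Sc^{-1}b\rangle=\min\{\Ec(\theta)\colon\ \theta\text{ is a flow with }\dv\theta=b\text{ on }U\}.
\end{equation}

\subsection{Detours in percolation.}\label{a-perc}

Let the edges of $\Z^d$ be open independently with probability $1-\eps$, where $\eps$ is smaller than a constant that depends on $d$. Let the root edges $\{x,o\}$ be open independently with probability $\kappa>0$. Let $\Cc$ be the unique infinite cluster of open lattice edges. A \emph{hole} is a connected component of $\Z^d\setminus\Cc$. Distances are measured in $\ell^\infty$. The following facts are standard, and we prove them by Tim\'ar's parity argument \cite{Ti}.

\begin{lemma}\label{l-perc}
There are random integers $\xi_x\geq0$ and $\zeta_x\geq1+2\xi_x$, and sites $x^*\in\Cc$ with $x^*=x$ for $x\in\Cc$. There are also open self-avoiding lattice paths $\gamma_e$ from $x^*$ to $y^*$, for $e=(x,y)$, and open self-avoiding paths $\gamma_x'$ from $x^*$ to $o$. They have the following properties.
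\begin{enumerate}
\item[(i)] $\P(\xi_x\geq n)\leq(C\eps)^n$ and $\P(\zeta_x\geq n)\leq C_\kappa\ee^{-c_\kappa n}$.
\item[(ii)] If $\xi_x=0$, then $x\in\Cc$ and $\gamma_e=e$ for all $e=(x,y)$. Otherwise these paths $\gamma_e$ stay within distance $2\xi_x$ of $x$. The path $\gamma'_x$ stays within distance $\zeta_x-1$ of $x$.
\item[(iii)] If $x$ lies in a hole $H$, then $H$ lies within distance $2\xi_x$ of $x$. Every site of $\Cc$ adjacent to $H$ is joined to $x^*$ by an open lattice path within the same distance of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call two edges adjacent if they lie on a common unit square. A \emph{defect} is a component of the set of closed lattice edges for this adjacency. A defect $D$ has diameter at most $|D|$. At most $C^n$ connected sets of $n$ edges contain a given edge, so almost surely all defects are finite. Let $\xi_x$ be the largest size of a defect whose bounding box contains $x$, or $0$ if there is none. A union bound gives the first part of (i). Let $\widehat D$ be the set of edges of the unit squares that contain an edge of $D$. It is connected, and all edges of $\widehat D\setminus D$ are open. We use twice that every cycle in $\Z^d$ is a sum of unit squares modulo two.

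First, the boundary edges of a hole $H$, which are closed, belong to one defect. If not, they split into two nonempty sets $A$ and $A'$ such that no square meets both. Every square, and hence every cycle, then contains an even number of edges of $A$. But $H$ and its complement are connected, so some cycle contains exactly one edge of $A$ and one of $A'$. This is a contradiction. The complement of the bounding box of the defect is connected, meets $\Cc$ and contains no boundary edge of $H$. So $H$ lies in this box.

Second, if $x,y\in\Cc$ are distinct endpoints of edges of a defect $D$, then an open path in $\widehat D$ joins them. Take a path $P_1\subset\widehat D$ and an open path $P_2$ from $x$ to $y$. Write $P_1+P_2=Z_1+Z_2$ modulo two, where $Z_1$ is a sum of squares that contain an edge of $D$, and $Z_2$ is a sum of squares that do not. The set $P_1+Z_1=P_2+Z_2$ lies in $\widehat D\setminus D$ and has odd degree exactly at $x$ and $y$. It therefore contains the required path.

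For each hole $H$, choose an adjacent site of $\Cc$ and let it be $x^*$ for all $x\in H$. Let $e=(x,y)$. If $e$ lies inside a hole, let $\gamma_e$ be the empty path. If $e$ is an open edge of $\Cc$, let $\gamma_e=e$. In the remaining cases $e$ belongs to a defect $D$, and $x^*,y^*$ are endpoints of edges of $D$. Then choose $\gamma_e$ in $\widehat D$. This gives (iii) and the assertions on $\gamma_e$.

Let $\gamma'_x$ be a shortest open path from $x^*$ to $o$, and let $\zeta_x$ be its length plus $1+2\xi_x$. At least $n$ sites can be reached from $x^*$ by fewer than $n$ open lattice edges. So the length exceeds $n$ with probability at most $(1-\kappa)^n$.
\end{proof}

Let $\vartheta$ be a finitely supported form on $\Z^d$, and let $\alpha$ be a finitely supported function. Giving each edge a fixed orientation, define
\[
\Tc\vartheta=\sum_e\vartheta(e)\,\gamma_e,\qquad\Tc'\alpha=\sum_x\alpha(x)\,\gamma'_x .
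\]
On $\Z^d$, we then have
\begin{equation}\label{divT}
\dv\Tc\vartheta=\sum_x\dv\vartheta(x)\,\delta_{x^*},\qquad\dv\Tc'\alpha=\sum_x\alpha(x)\,\delta_{x^*}.
\end{equation}
Write $\|\cdot\|_q$ for the norm in $L^q(\P)$, $q\geq1$. By Lemma~\ref{l-perc}(i) and Markov's inequality, for $r\geq1$,
\begin{equation}\label{T0}
\P(3\xi_x\geq r)^{1/q}\leq C_q\,\eps^{1/q}r^{-2d},\qquad\P(\zeta_x\geq r)^{1/q}\leq C_{q,\kappa}\,r^{-2d}.
\end{equation}
Lemma~\ref{l-perc}(ii) and Minkowski's inequality now give, for every edge $e'$,
\begin{align}
\|\Tc\vartheta(e')-\vartheta(e')\|_q&\leq C_q\,\eps^{1/q}\sum_{e=(x,y)}|\vartheta(e)|\,r(x,e')^{-2d},\label{T1}\\
\|\Tc'\alpha(e')\|_q&\leq C_{q,\kappa}\sum_x|\alpha(x)|\,r(x,e')^{-2d}.\label{T2}
\end{align}

\begin{thebibliography}{ABK06b}

\bibitem[ABK06a]{ABKa} S.~Adams, J.-B.~Bru and W.~K\"onig, Large deviations for trapped interacting Brownian particles and paths, \emph{Ann. Probab.} 34 (2006).

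\bibitem[ABK06b]{ABKb} S.~Adams, J.-B.~Bru and W.~K\"onig, Large systems of path-repellent Brownian motions in a trap at positive temperature, \emph{Electron. J. Probab.} 11 (2006).

\bibitem[BBS15]{BBS} R.~Bauerschmidt, D.~C.~Brydges and G.~Slade, Logarithmic correction for the susceptibility of the 4-dimensional weakly self-avoiding walk: a renormalisation group analysis, \emph{Comm. Math. Phys.} 337 (2015).

\bibitem[BaS20]{BaSl} R.~Bauerschmidt and G.~Slade, Mean-field tricritical polymers, \emph{Probab. Math. Phys.} 1 (2020).

\bibitem[BrS85]{BrSp} D.~Brydges and T.~Spencer, Self-avoiding walk in 5 or more dimensions, \emph{Comm. Math. Phys.} 97 (1985).

\bibitem[Cl10]{Cl} N.~Clisby, Accurate estimate of the critical exponent $\nu$ for self-avoiding walks via a fast implementation of the pivot algorithm, \emph{Phys. Rev. Lett.} 104 (2010).

\bibitem[dC75]{dC} J.~des Cloizeaux, The Lagrangian theory of polymer solutions at intermediate concentrations, \emph{J. Physique} 36 (1975).

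\bibitem[Di14]{Di} J.~Ding, Asymptotics of cover times via Gaussian free fields: bounded-degree graphs and general trees, \emph{Ann. Probab.} 42 (2014).

\bibitem[DKY14]{DKY} H.~Duminil-Copin, G.~Kozma and A.~Yadin, Supercritical self-avoiding walks are space-filling, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 50 (2014).

\bibitem[Ed66]{Ed} S.~F.~Edwards, The theory of polymer solutions at intermediate concentration, \emph{Proc. Phys. Soc.} 88 (1966).

\bibitem[Fl49]{Fl} P.~J.~Flory, The configuration of real polymer chains, \emph{J. Chem. Phys.} 17 (1949).

\bibitem[GI95]{GI} S.~E.~Golowich and J.~Z.~Imbrie, The broken supersymmetry phase of a self-avoiding random walk, \emph{Comm. Math. Phys.} 168 (1995).

\bibitem[HS92]{HS} T.~Hara and G.~Slade, Self-avoiding walk in five or more dimensions. I. The critical behaviour, \emph{Comm. Math. Phys.} 147 (1992).

\bibitem[HTV12]{HTV} I.~Horv\'ath, B.~T\'oth and B.~Vet\H{o}, Diffusive limits for `true' (or myopic) self-avoiding random walks and self-repellent Brownian polymers in $d\geq3$, \emph{Probab. Theory Related Fields} 153 (2012).

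\bibitem[HLT21]{HLT} Y.~Hu, R.~Lyons and P.~Tang, A reverse Aldous--Broder algorithm, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 57 (2021).

\bibitem[JRS03]{JRS} J.~L.~Jacobsen, N.~Read and H.~Saleur, Dense loops, supersymmetry, and Goldstone phases in two dimensions, \emph{Phys. Rev. Lett.} 90 (2003).

\bibitem[KT17]{KT} G.~Kozma and B.~T\'oth, Central limit theorem for random walks in doubly stochastic random environment: $H_{-1}$ suffices, \emph{Ann. Probab.} 45 (2017).

\bibitem[LJ15]{LJ} Y.~Le Jan, Markov loops, complex free field and Eulerian circuits, arXiv:1405.2879.

\bibitem[LP16]{LP} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem[Mc80]{Mc} A.~J.~McKane, Reformulation of $n\to0$ models using anticommuting scalar fields, \emph{Phys. Lett. A} 76 (1980).

\bibitem[PS80]{PS} G.~Parisi and N.~Sourlas, Self avoiding walk and supersymmetry, \emph{J. Physique Lett.} 41 (1980).

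\bibitem[St99]{St} R.~P.~Stanley, \emph{Enumerative Combinatorics, Vol.~2}, Cambridge University Press, 1999.

\bibitem[Ti13]{Ti} \'A.~Tim\'ar, Boundary-connectivity via graph theory, \emph{Proc. Amer. Math. Soc.} 141 (2013).

\bibitem[Wi11]{Wi} J.~P.~Wittmer et al., Scale-free static and dynamical correlations in melts of monodisperse and Flory-distributed homopolymers, \emph{J. Stat. Phys.} 145 (2011).

\end{thebibliography}

\end{document}
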